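\documentclass[letterpaper]{amsart}
\usepackage{amssymb,mathtools,mathrsfs,dsfont,slashed}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\N}{{\mathds{N}}}
\newcommand{\Z}{{\mathds{Z}}}
\newcommand{\R}{{\mathds{R}}}
\newcommand{\F}{{\mathds{F}}}
\newcommand{\Len}{{\mathds{L}}}
\newcommand{\one}{{\mathds{1}}}
\newcommand{\A}{{\mathfrak{A}}}
\newcommand{\Lip}{{\mathsf{L}}}
\newcommand{\Sep}{{\mathsf{S}}}
\newcommand{\Per}{{\mathscr{P}}}
\newcommand{\Cen}{{\mathscr{C}}}
\newcommand{\Net}{{\mathscr{N}}}
\newcommand{\Dirac}{{\slashed{D}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mid}{\operatorname{Mid}}
\newcommand{\dom}[1]{\operatorname{dom}\left({#1}\right)}
\newcommand{\schur}[1]{\left\|{#1}\right\|_{\mathrm{Schur}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
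\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Metric spectral triples on relatively hyperbolic groups and lattices]{Metric spectral triples on relatively hyperbolic groups and on lattices in products of rank one groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L87, 58B34, 20F67.}
\keywords{Spectral triples, Quantum metric spaces, Twisted group C*-algebras, Relatively hyperbolic groups, Lattices, Schur multipliers.}

\begin{abstract}
A proper length function on a discrete group defines a spectral triple on each of its reduced twisted C*-algebras. A basic problem of noncommutative metric geometry is to decide when this triple is metric, that is, when Connes' distance induces the weak-$^\ast$ topology on the state space. We prove that it is metric for every word length on every finitely generated group which is hyperbolic relative to virtually nilpotent subgroups. This contains the theorems of Ozawa--Rieffel and Christ--Rieffel on word lengths, and it covers all lattices in rank one simple Lie groups and all limit groups. We prove the same for every cocompact lattice, irreducible or not, in a product of rank one groups, with its Riemannian length. Both results follow from an inequality of Gagliardo--Nirenberg type, whose constants do not depend on the cocycle.
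\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Connes observed in \cite{Connes89} that the Dirac operator of a spectral triple measures distances between the states of a C*-algebra. His main noncommutative examples came from groups: if $\Len$ is a proper length function on a discrete group $G$, then multiplication by $\Len$ on $\ell^2(G)$ is a Dirac operator for the reduced C*-algebra of $G$, and also for its twist $C^\ast_{\mathrm{red}}(G,\sigma)$ by any $2$-cocycle $\sigma$. A spectral triple is \emph{metric} when its distance induces the weak-$^\ast$ topology on the state space. This requirement, singled out by Rieffel \cite{Rieffel98}, gives access to noncommutative metric geometry. Metric spectral triples define quantum compact metric spaces, and they are the objects compared by Latr\'emoli\`ere's spectral propinquity \cite{Latremoliere22}.

Farsi, Latr\'emoli\`ere and Packer \cite{FLP} proved convergence theorems for the spectral propinquity and applied them to twisted group C*-algebras. Their theorem on inductive limits of groups has the metric property as a hypothesis. Their examples, the noncommutative solenoids and certain Bunce-Deddens algebras, come from Abelian groups with a length of bounded doubling, for which this hypothesis can be checked. The present paper addresses the underlying question, first studied in \cite{Rieffel02}: for which groups are the spectral triples of the natural length functions metric?

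\medskip

Few cases appear in the literature. Rieffel treated $\Z^d$ \cite{Rieffel02}. Ozawa and Rieffel treated word lengths on hyperbolic groups \cite{OR05}, and Austad extended their theorem to hyperbolic weakly geodesic lengths \cite{Austad26}. Christ and Rieffel treated lengths of bounded doubling, hence word lengths on virtually nilpotent groups \cite{CR17}; see \cite{LongWu21} for the twisted case. Austad and Kyed showed that the property survives a direct product with a finite, Abelian or infinite dihedral group \cite{AK26}. Under the rapid decay property, one obtains quantum metrics from iterated commutators \cite{AC04}, but these are not the metrics of the spectral triple. Some hypothesis on the group is needed, since Klisse found that word lengths on $(\Z/2\Z)\wr\F_d$ give counterexamples for $d\geq 2$ \cite{Klisse26}.

The hyperbolic and the nilpotent cases were settled by different methods, and neither method applies to a group with both features. Bounded doubling forces polynomial growth. The Haagerup-type condition of \cite{OR05} fails for every group which contains $\Z^4$ or the Heisenberg group \cite[Corollary 5.6]{OR05}, and thus for non-uniform lattices in $\mathrm{SO}(5,1)$ or $\mathrm{SU}(2,1)$. Ozawa and Rieffel asked for an approach which covers hyperbolic groups and $\Z^d$ at once. Our first main result gives such an approach, and reaches the groups in which the two geometries coexist.

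\begin{theorem*}[Corollary (\ref{relhyp-cor})]
Let $G$ be a finitely generated group, hyperbolic relative to a finite family of virtually nilpotent subgroups. For every word length $\Len$ and every $2$-cocycle $\sigma$ on $G$, the spectral triple $(C^\ast_{\mathrm{red}}(G,\sigma),\ell^2(G),M_\Len)$ is metric.
\end{theorem*}

This class contains the hyperbolic groups and the virtually nilpotent groups. It also contains all lattices in rank one simple Lie groups with finite center, the fundamental groups of complete finite volume manifolds of pinched negative curvature \cite{Bowditch12}, limit groups \cite{Dahmani03}, and CAT(0) groups with isolated flats \cite{HK05}.

\medskip

Our second main result concerns lattices of higher rank.

\begin{theorem*}[Corollary (\ref{lattice-cor})]
Let $G$ be a cocompact lattice in a finite product of rank one simple groups over local fields, and let $X$ be the product of the associated symmetric spaces and trees, with its CAT(0) metric. Let $\Len$ be a length function on $G$ at bounded distance from $g\mapsto d(o,go)$, for some $o\in X$. For every $2$-cocycle $\sigma$ on $G$, the spectral triple $(C^\ast_{\mathrm{red}}(G,\sigma),\ell^2(G),M_\Len)$ is metric.
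\end{theorem*}

The lattice may be irreducible, and it may have property (T), as in $\mathrm{Sp}(2,1)\times\mathrm{Sp}(2,1)$. Both theorems are cases of Theorem (\ref{main-thm}), on groups acting properly and cocompactly on products of relatively hyperbolic spaces. That theorem is quantitative: there are $C,\alpha>0$, independent of $\sigma$, such that
\begin{equation*}
\|a\|\leq C\,\tr(a^2)^{\alpha/2}\,\|[M_\Len,a]\|^{1-\alpha}
\end{equation*}
for all self-adjoint $a$ of trace zero with bounded commutator. Our method does not cover lattices in simple groups of higher rank, nor the $\ell^1$ metric on a product.

\medskip

We now describe the proof. The commutator with $M_\Len$ controls only the part of an operator which changes the distance to a base point. An operator may connect very distant points while almost preserving the distance to every base point. Indeed, Austad and Kyed built matrices over the group algebra of $\F_2$ which do so, and deduced that the matricial form of the metric property fails for $\F_2$ \cite{AK26}. We therefore estimate the number $\tr(b^3)$ instead of the norm of $b$. This number is a sum over the triangles of $G$, and it can be computed with any of the three vertices as base point. Triangles which are far from an equilateral tripod are controlled by the commutator, as seen from a suitable vertex. The remaining triangles have a center which is almost determined by each side, so they are controlled by Hilbert--Schmidt norms. De Giorgi's iteration \cite{DeGiorgi57} converts the resulting inequality into a norm estimate.

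Section (\ref{criterion-sec}) contains this iteration. Section (\ref{schur-sec}) is the heart of the paper: we separate the two kinds of triangles by invariant functions which are Schur multipliers from all three vertices at once. Section (\ref{main-sec}) concludes. Several ingredients have precedents. The use of the commutator to discard entries between distant annuli comes from \cite{OR05,CR17}. Centers of triangles, and the Hilbert--Schmidt estimate they provide, come from the study of rapid decay \cite{DS05b,Sapir15}. Schur multipliers built from small sets attached to geodesics were used by Ozawa \cite{Ozawa08}.

\section{A Tracial Criterion for Metric Spectral Triples on Twisted Group C*-algebras}\label{criterion-sec}

In this section, we reduce the metric property to an inequality for the trace of the cube of a positive element. We first fix our notation.

\subsection{Preliminaries: Length Functions and Spectral Triples}

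Let $G$ be a countable group with unit $e$. A \emph{length function} $\Len:G\rightarrow[0,\infty)$ is subadditive, invariant under inversion, and vanishes exactly at $e$. We always assume that it is \emph{proper}, meaning that its balls are finite. Let $\sigma$ be a circle-valued $2$-cocycle on $G$. We may assume that $\sigma(e,e)=1$. The formulas
\begin{equation*}
\lambda(g)\delta_x\coloneqq\sigma(g,x)\delta_{gx}\quad\text{and}\quad\rho(g)\delta_x\coloneqq\sigma(x,g)\delta_{xg}
\end{equation*}
define two commuting families of unitaries on $\ell^2(G)$, and the first one generates $\A\coloneqq C^\ast_{\mathrm{red}}(G,\sigma)$.

\begin{notation}
For an operator $a$ on $\ell^2(G)$, we write $a(x,y)\coloneqq\langle a\delta_y,\delta_x\rangle$. The map $\tr:a\mapsto a(e,e)$ is a faithful tracial state on $\A$, and we set $\|a\|_2\coloneqq\|a\delta_e\|$. For $A\subseteq G$, we denote by $\one_A$ both the indicator of $A$ and the projection onto $\ell^2(A)$.
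\end{notation}

Let $\Dirac\coloneqq M_\Len$ be the operator of multiplication by $\Len$. Let $\dom{\Lip}$ be the space of all self-adjoint $a\in\A$ which preserve $\dom{\Dirac}$ and for which $[\Dirac,a]$ is bounded. For such $a$, we set
\begin{equation*}
\Lip(a)\coloneqq\|[\Dirac,a]\|\quad\text{and}\quad\|a\|_\Lip\coloneqq\|a\|+\Lip(a)\text.
\end{equation*}
Since $\Dirac\delta_e=0$, we have
\begin{equation}\label{tail-eq}
\|\Dirac a\delta_e\|\leq\Lip(a)\text.
\end{equation}

\begin{definition}
The spectral triple $(\A,\ell^2(G),\Dirac)$ is \emph{metric} when the formula
\begin{equation*}
\mathsf{mk}_\Lip(\varphi,\psi)\coloneqq\sup\left\{|\varphi(a)-\psi(a)|:a\in\dom{\Lip},\ \Lip(a)\leq1\right\}
\end{equation*}
defines a metric on the state space of $\A$ which induces the weak-$^\ast$ topology.
\end{definition}

\begin{theorem}[{\cite[Proposition 1.3]{OR05}}]\label{tb-thm}
The spectral triple $(\A,\ell^2(G),\Dirac)$ is metric if, and only if, the set $\{a\in\dom{\Lip}:\Lip(a)\leq1,\ \tr(a)=0\}$ is totally bounded in $\A$.
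\end{theorem}

\subsection{Main result}

\begin{theorem}\label{criterion-thm}
Assume that there exist $C_0,\nu>0$ such that, for all positive $b\in\dom{\Lip}$ and all $s\geq1$,
\begin{equation}\label{cubic-eq}
\tr(b^3)\leq C_0\,\|b\|_2^2\left(s^\nu\|b\|_2+\frac{\|b\|_\Lip}{s}\right)\text.
\end{equation}
Let $\alpha\coloneqq\frac{1}{\nu+1}$. There exists $C$, depending only on $C_0$, $\nu$ and $\Len$, such that
\begin{equation}\label{GN-eq}
\|a\|\leq C\,\|a\|_2^{\alpha}\,\Lip(a)^{1-\alpha}
\end{equation}
for all $a\in\dom{\Lip}$ with $\tr(a)=0$. Moreover, the spectral triple $(\A,\ell^2(G),\Dirac)$ is metric.
\end{theorem}

\begin{proof}
The choice $s=(\|b\|_\Lip/\|b\|_2)^\alpha$ in Expression (\ref{cubic-eq}) gives
\begin{equation}\label{nash-eq}
\tr(b^3)\leq2C_0\,\|b\|_2^{2+\alpha}\,\|b\|_\Lip^{1-\alpha}\text.
\end{equation}
Fix a smooth function $f:\R\rightarrow[0,1]$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Since $f'$ has compact support, there is a Schwartz function $\varphi$ with $f(t)=\int\varphi(\xi)\frac{e^{i\xi t}-1}{i\xi}\,d\xi$. For $a\in\dom{\Lip}$, Duhamel's formula gives $\|[\Dirac,e^{i\xi a}]\|\leq|\xi|\Lip(a)$. Hence $f(a)\in\dom{\Lip}$ and $\Lip(f(a))\leq\|\varphi\|_{L^1}\Lip(a)$.

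Let $a\in\dom{\Lip}$ with $\|a\|=1$. Replacing $a$ by $-a$ if needed, we assume that $1$ lies in its spectrum. For $j\in\N$, set
\begin{equation*}
t_j\coloneqq\tfrac12\left(1-2^{-j}\right),\qquad b_j\coloneqq f\left(2^{j+2}(a-t_j)\right),\qquad y_j\coloneqq\|b_j\|_2^2\text.
\end{equation*}
The function which defines $b_j$ vanishes on $(-\infty,t_j]$ and equals $1$ on $[t_{j+1},\infty)$. Thus $b_{j+1}^2\leq b_j^3$. Also, $y_j\geq\|(2a-1)_+\|_2^2>0$, because the trace is faithful. By Expression (\ref{nash-eq}), there is $C_1$, depending only on $C_0$ and $f$, such that
\begin{equation*}
y_{j+1}\leq A\,2^j\,y_j^{1+\alpha/2},\quad\text{where }A\coloneqq C_1\|a\|_\Lip^{1-\alpha}\text.
\end{equation*}
If we had $Ay_0^{\alpha/2}\leq2^{-2/\alpha}$, then induction would give $y_j\leq2^{-2j/\alpha}y_0$, contradicting our lower bound on $y_j$. So $Ay_0^{\alpha/2}>2^{-2/\alpha}$. Since $y_0\leq16\|f'\|_\infty^2\|a\|_2^2$, we obtain by homogeneity a constant $C_2$ such that, for all $a\in\dom{\Lip}$,
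\begin{equation}\label{GN-weak-eq}
\|a\|\leq C_2\,\|a\|_2^\alpha\,\|a\|_\Lip^{1-\alpha}\text.
\end{equation}

Assume now that $\tr(a)=0$. Expression (\ref{tail-eq}) gives $\|a\|_2\leq\Lip(a)/\min_{g\neq e}\Len(g)$. If $\|a\|\geq\Lip(a)$, then Expression (\ref{GN-weak-eq}) bounds $\|a\|$ by a fixed multiple of $\|a\|_2$. In all cases, $\|a\|_\Lip$ is therefore at most a fixed multiple of $\Lip(a)$, and Expression (\ref{GN-eq}) follows.

By Expression (\ref{tail-eq}) and the properness of $\Len$, the set in Theorem (\ref{tb-thm}) is totally bounded for $\|\cdot\|_2$. By Expression (\ref{GN-eq}), any two of its elements satisfy $\|a-a'\|\leq2C\|a-a'\|_2^\alpha$. This set is thus totally bounded in $\A$.
\end{proof}

\section{Schur Multipliers on the Triangles of a Relatively Hyperbolic Space}\label{schur-sec}

We now construct the functions which sort triangles according to their distance from an equilateral tripod. We begin with the facts that we need on Schur multipliers and on relative hyperbolicity.

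\subsection{Preliminaries: Schur Multipliers}

The \emph{Schur norm} $\schur{m}$ of a kernel $m$ is the infimum of $\sup_x\|\xi(x)\|\sup_y\|\eta(y)\|$ over all factorizations $m(x,y)=\langle\xi(x),\eta(y)\rangle$ through a Hilbert space. If $m\bullet b$ denotes the entrywise product of $m$ with an operator $b$, then $\|m\bullet b\|\leq\schur{m}\|b\|$. The Schur norm is submultiplicative, dominates the supremum norm, and is the supremum of the Schur norms of the finite submatrices \cite[Chapter 5]{Pisier01}. For a function of one of the two variables, it equals the supremum norm.

If $m$ is integer valued and $|f|\leq1$, then $\schur{f\circ m}$ is bounded in terms of $\schur{m}$ alone. Indeed, by interpolation, $f\circ m$ is a polynomial in $m$ of controlled degree and coefficients.

A family of sets has \emph{multiplicity} $M$ when each point lies in at most $M$ of them.

\begin{lemma}\label{overlap-lemma}
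Let $(A_i)$ and $(B_i)$ be families of sets of multiplicities $M$ and $M'$. If each kernel $m_i$ is supported on $A_i\times B_i$, then $\schur{\sum_im_i}\leq\sqrt{MM'}\sup_i\schur{m_i}$. The same holds with operator norms in place of Schur norms.
\end{lemma}

\begin{proof}
For Schur norms, take the direct sum of factorizations of the $m_i$ whose vectors vanish outside of $A_i$ and $B_i$, respectively. For operator norms, note that $\sum_i\|\one_{A_i}\xi\|\|\one_{B_i}\eta\|\leq\sqrt{MM'}\|\xi\|\|\eta\|$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{notation}
A function $m$ on $G^3$ is \emph{invariant} when $m(xg,yg,zg)=m(x,y,z)$ for all $x,y,z,g\in G$. In this case, we set
\begin{equation*}
m^{[1]}(y,z)\coloneqq m(e,y,z),\quad m^{[2]}(z,x)\coloneqq m(x,e,z),\quad m^{[3]}(x,y)\coloneqq m(x,y,e)\text,
\end{equation*}
and $\schur{m}\coloneqq\max_j\schur{m^{[j]}}$.
\end{notation}

\subsection{Preliminaries: Admissible Spaces}

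\begin{definition}\label{admissible-def}
An \emph{admissible space} $(X,H,\Per)$ is given by a proper geodesic metric space $(X,d)$, a group $H$ acting cocompactly on $X$ by isometries, and a family $\Per$ of subsets of $X$, of one of the following two kinds.
\begin{enumerate}
\item[(A)] The space $X$ is Gromov hyperbolic, $H$ is its full isometry group, and $\Per=\emptyset$.
\item[(B)] The group $H$ is discrete, acts properly, and is hyperbolic relative to infinite virtually nilpotent subgroups $\Gamma_1,\ldots,\Gamma_k$, called \emph{peripheral}. For some $o'\in X$, we have $\Per=\{h\Gamma_jo':h\in H,\ 1\leq j\leq k\}$. We allow $k=0$, and we allow $\Gamma_1=H$.
\end{enumerate}
\end{definition}

\begin{convention}
In this section, we fix an admissible space. Constants implied by the symbol $O$ depend only on this space. Two points, sets or numbers are \emph{near} each other when their distance is $O(1)$. In an implication, the constant in the conclusion may depend on the constants in the hypothesis.
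\end{convention}

We use relative hyperbolicity only through the following statement on the \emph{transient points} of geodesics, a notion due to Hruska \cite{Hruska10}.

\begin{theorem}[{\cite{DS05,Hruska10,Sisto12,Sisto17}}]\label{transient-thm}
There is a constant $K\geq1$, and each geodesic segment $\gamma$ of $X$ has a closed subset $T(\gamma)$, containing its endpoints and depending $H$-equivariantly on $\gamma$, with the following properties.
\begin{enumerate}
\item[(T1)] If $\gamma_1,\gamma_2,\gamma_3$ form a triangle, then each point of $T(\gamma_1)$ is within $K$ of $T(\gamma_2)\cup T(\gamma_3)$.
\item[(T2)] Each component of $\gamma\setminus T(\gamma)$ lies in the $K$-neighborhood of some $P\in\Per$.
\item[(T3)] If both endpoints of $\gamma$ are near $P\in\Per$, then every point of $\gamma$ is near $P$, and every point of $T(\gamma)$ is near an endpoint of $\gamma$.
\item[(T4)] If $p,p'\in P\in\Per$ are closest points in $P$ to the two endpoints of $\gamma$, and $d(p,p')\geq K$, then $p$ and $p'$ are within $K$ of $T(\gamma)$.
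\end{enumerate}
\end{theorem}

When $\Per=\emptyset$, we take $T(\gamma)=\gamma$, and (T1) is the thinness of triangles. When $\Gamma_1=H$, we take the endpoints of $\gamma$. In the other cases, $X$ is hyperbolic relative to $\Per$ by \cite{DS05}. The first half of (T3) is then \cite[Lemma 4.15]{DS05}, and the remaining properties are collected in \cite[Section 3]{Sisto17}.

Peripheral subgroups are finitely generated and undistorted \cite{Osin06}. By \cite{Bass72}, a ball of radius $r\geq1$ in $P\in\Per$ therefore has cardinality comparable to $r^{D(P)}$, for some integer $D(P)$. This cardinality does not depend on the center of the ball. We let $D$ be the largest of the $D(P)$, with $D=0$ if $\Per=\emptyset$.

In case (A), there may be no $H$-invariant discrete subset of $X$. A standard random construction provides a substitute.

\begin{lemma}\label{net-lemma}
After increasing $K$, there exist a random set $\Net\subseteq X$ and random maps $\pi_P:X\rightarrow P$, for $P\in\Per$, whose joint law is $H$-invariant, such that almost surely:
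\begin{itemize}
\item each point of $X$ is within $K$ of a point of $\Net$,
\item each ball of radius $O(1)$ contains $O(1)$ points of $\Net$,
\item $\pi_P(x)$ is a closest point to $x$ in $P$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (B), let $\Net\coloneqq Ho'$. Give its points independent uniform labels in $[0,1]$, and let $\pi_P(x)$ be the closest point with the least label.

In case (A), the image of a left Haar measure of $H$ under an orbit map is an invariant Radon measure on $X$. Let $\Xi_1,\Xi_2,\ldots$ be independent Poisson processes with this intensity. Start from the empty set, and at step $j$, add each point of $\Xi_j$ which is at distance more than $1$ from the other points of $\Xi_j$ and from the points already chosen. The resulting set $\Net$ is $1$-separated, which gives the second property by properness and cocompactness. Let $u$ be a point of the orbit. Almost surely, some $\Xi_j$ has exactly one point within distance $2$ of $u$, and that point is within distance $1$ of $u$. Then $d(u,\Net)\leq2$. Applying this to a countable dense subset of the orbit gives the first property.
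\end{proof}

\subsection{The Centers of a Triangle}

We fix a realization of the objects of Lemma (\ref{net-lemma}); our estimates will not depend on this choice. We also fix a countable group $G$, a morphism from $G$ to $H$, and a point $o\in X$. \emph{In all metric expressions, an element $x\in G$ stands for the point $x^{-1}o$ of $X$.} Right translations of $G$ then act as isometries of $X$.

\begin{notation}
Let $\Cen$ consist of the members of $\Per$ and the singletons of $\Net$. For $c\in\Cen$ and $x,y\in X$, we set
\begin{equation*}
r_c(x)\coloneqq d(x,c)\quad\text{and}\quad d_c(x,y)\coloneqq d(\pi_c(x),\pi_c(y))\text,
\end{equation*}
where $\pi_c$ is constant when $c$ is a singleton. We write $T(x,y)$ for the union of the sets $T(\gamma)$ over all geodesics $\gamma$ from $x$ to $y$.
\end{notation}

By (T1), each point of $T(x,y)$ is within $K$ of each of these sets $T(\gamma)$. Note also that $O(1)$ members of $\Cen$ are near any given point, and that (T3) holds trivially for singletons.

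\begin{lemma}\label{entry-lemma}
If $u\in X$ is near $c\in\Cen$ and near $T(x,y)$, then $u$ is near $\pi_c(x)$ or near $\pi_c(y)$.
\end{lemma}

\begin{proof}
By two uses of (T1), the point $u$ is near one of the sets $T(x,\pi_c(x))$, $T(\pi_c(x),\pi_c(y))$ and $T(\pi_c(y),y)$. For the second set, we apply (T3). For the first, we note that $d(v,c)=d(v,\pi_c(x))$ for all $v$ on a geodesic from $x$ to $\pi_c(x)$. The third is similar.
\end{proof}

The existence of a central point or coset for each triangle is known from \cite{DS05b}. We need centers which can be recognized by Schur multipliers.

\begin{lemma}\label{kappa-lemma}
There exist symmetric kernels $\kappa_c:G\times G\rightarrow\{0,1\}$, for $c\in\Cen$, such that:
\begin{enumerate}
\item $\schur{\kappa_c}=O(1)$,
\item if $\kappa_c(x,y)=1$, then $\pi_c(x)$ and $\pi_c(y)$ are near $T(x,y)$,
\item for all $x,y,z\in G$, there exists $c\in\Cen$ with $\kappa_c(x,y)\kappa_c(y,z)\kappa_c(z,x)=1$.
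\end{enumerate}
\end{lemma}

\begin{proof}
For $P\in\Per$, we set $\kappa_P(x,y)=1$ exactly when $d_P(x,y)\geq K$. Then (2) is (T4). Moreover, $1-\kappa_P(x,y)$ is the inner product in $\ell^2(P)$ of $\delta_{\pi_P(x)}$ with the indicator of the open ball of radius $K$ around $\pi_P(y)$, which gives (1).

We next find a constant $K_1$ with the following property: if no $P\in\Per$ satisfies (3) for $(x,y,z)$, then some point of $\Net$ is within $K_1$ of each of $T(x,y)$, $T(y,z)$ and $T(z,x)$. It suffices to find a point of $X$ near these three sets. Let $\gamma$ be a geodesic from $x$ to $y$. Let $u$ be the last point of $T(\gamma)$ within $K$ of $T(z,x)$. Let $v$ be the first point of $T(\gamma)$, from $u$ onward, within $K$ of $T(y,z)$. By (T1), no point of $T(\gamma)$ lies strictly between $u$ and $v$.

We may assume that $d(u,v)$ exceeds a large constant, since otherwise $u$ is the point we seek. By (T2), both $u$ and $v$ are within $K$ of some $P\in\Per$. As $d(x,v)\geq r_P(x)-K+d(u,v)$, the point $v$ is far from $\pi_P(x)$, so it is near $\pi_P(y)$ by Lemma (\ref{entry-lemma}). Likewise, $u$ is near $\pi_P(x)$. Hence $d_P(x,y)\geq2K$. Since $P$ does not satisfy (3), one of $d_P(z,x)$ and $d_P(y,z)$ is less than $K$. If $d_P(z,x)<K$, then $d_P(y,z)\geq K$, so $\pi_P(z)$ is near both $u$ and $T(y,z)$, and $u$ is the point we seek. In the other case, $v$ is.

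Let $R\coloneqq K_1+4K+1$ and $u\in\Net$. For $x,x'\in G$, we write $x\sim x'$ when
\begin{equation*}
\lfloor d(x,v)-d(x,u)\rfloor=\lfloor d(x',v)-d(x',u)\rfloor\quad\text{for all $v\in\Net$ with $d(u,v)\leq R$.}
\end{equation*}
We set $\kappa_{\{u\}}(x,y)=1$ exactly when $d(u,T(x',y'))\leq K_1$ for some $x'\sim x$ and $y'\sim y$. Then (3) holds. Since $\sim$ has $O(1)$ classes, so does (1).

To prove (2), let $x',y'$ be as above. By (T1), the point $u$ is within $K_1+2K$ of one of $T(x,y)$, $T(x,x')$ and $T(y,y')$. By symmetry, we need only consider $T(x,x')$, in which case
\begin{equation}\label{through-eq}
d(x,x')\geq d(x,u)+d(x',u)-2K_1-4K\text.
\end{equation}
Suppose that $d(u,x)\geq R$. Choose $v\in\Net$ within $K$ of the point at distance $R-K$ from $u$ on a geodesic from $u$ to $x$. Then $d(x,v)\leq d(x,u)-R+2K$, and so $d(x',v)\leq d(x',u)-R+2K+1$. The sum of these two inequalities contradicts Expression (\ref{through-eq}). Thus $u$ is within $R$ of $x\in T(x,y)$.
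\end{proof}

\begin{definition}
Let $\mu_c(x,y,z)\coloneqq\kappa_c(x,y)\kappa_c(y,z)\kappa_c(z,x)$. We call $c\in\Cen$ a \emph{center} of $(x,y,z)$ when $\mu_c(x,y,z)=1$.
\end{definition}

For the rest of this subsection, we fix $z\in G$, and we regard functions on $G^3$ as kernels in their first two variables. For each $x\in G$, we choose a geodesic $[z,x]$. We let $x_t$ be its point at distance $t\geq0$ from $z$, with $x_t=x$ when $t\geq d(z,x)$. We set $I(x)\coloneqq\{c\in\Cen:\kappa_c(z,x)=1\}$, and we define the \emph{span} of $c\in I(x)$ as the interval
\begin{equation*}
S_c(x)\coloneqq\left[r_c(z),\,r_c(z)+d_c(z,x)\right]\text.
\end{equation*}

\begin{lemma}\label{span-lemma}
Let $x\in G$.
\begin{enumerate}
\item If $c\in I(x)$, then
\begin{equation}\label{additive-eq}
d(z,x)=r_c(z)+d_c(z,x)+r_c(x)+O(1)\text.
\end{equation}
This formula also holds for any $z,x\in X$ and $c\in\Per$ with $d_c(z,x)\geq K$.
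\item If $c\in I(x)$, then $\pi_c(z)$ is near $x_{r_c(z)}$, and $c$ is near $x_t$ whenever $t$ is near $S_c(x)$.
\item The number of $c\in I(x)$ whose span meets a given interval of length $W\geq1$ is $O(W)$. Only $O(1)$ of them have a span of length at least $W/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both situations of (1), the points $\pi_c(z)$ and $\pi_c(x)$ are near points $x_s$ and $x_{s'}$, with $s,s'\leq d(z,x)$. Up to $O(1)$, we have $s=r_c(z)$, $d(z,x)-s'=r_c(x)$ and $|s'-s|=d_c(z,x)$. Since $x_{s'}$ is near $c$, we also have $s'\geq s-O(1)$. This proves (1), and (2) follows from (T3). By (2), any given number is near $O(1)$ spans. We get (3) by applying this to the points of a grid of mesh $1$, and then of mesh $W/2$.
\end{proof}

\begin{lemma}\label{branch-lemma}
Let $c$ be a center of $(x,y,z)$, and let $0\leq t\leq\min\{d(z,x),d(z,y)\}$.
\begin{enumerate}
\item If $t\leq r_c(z)$, then some member of $\Cen$ is near both $x_t$ and $y_t$.
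\item If some member of $\Cen$ is near both $x_t$ and $y_t$, then $t\leq\max S_c(x)+O(1)$.
\item Every center of $(x,y,z)$ is near $\pi_c(z)$ or near $\pi_c(x)$.
\end{enumerate}
By symmetry, we may exchange $x$ and $y$ in (2) and (3).
\end{lemma}

\begin{proof}
(1) Choose $x_s\in T([z,x])$ near $\pi_c(z)$. If $t\geq s$, then $t$ is near $r_c(z)$, and $c$ itself is near $x_t$ and $y_t$. So we assume $t<s$. By Expression (\ref{additive-eq}), applied to the three sides, the distance from $z$ to any geodesic between $x$ and $y$ is at least
\begin{equation*}
\tfrac12\left(d(z,x)+d(z,y)-d(x,y)\right)\geq r_c(z)-O(1)\text.
\end{equation*}
Let $x_r\in T([z,x])$ with $r\leq s$. By (T1), either $x_r$ is near $[z,y]$, or $r$ is near $s$. In the latter case, $x_r$ is near $\pi_c(z)$, hence again near $[z,y]$. Thus $x_r$ is near $y_r$.

If $x_t\in T([z,x])$, then a point of $\Net$ near $x_t$ is as required. Otherwise, (T2) gives $r<t<r'\leq s$ and $P\in\Per$ such that $x_r,x_{r'}\in T([z,x])$, and $x_r,x_t,x_{r'}$ are near $P$. Then $y_r$ and $y_{r'}$ are near $P$, and so is $y_t$ by (T3).

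(2) Consider a geodesic quadrilateral with vertices $x,x_t,y_t,y$, two of whose sides are final segments of $[z,x]$ and $[z,y]$. The point $\pi_c(x)$ is near $T(x,y)$. By (T1), it is near one of these two segments or near $T(x_t,y_t)$. In the latter case, it is near $x_t$ or $y_t$ by (T3). Hence $t-O(1)\leq d(z,\pi_c(x))\leq\max S_c(x)$.

(3) Let $c'$ be a center. The number $t'\coloneqq\min\{r_{c'}(z),d(z,x),d(z,y)\}$ is near $r_{c'}(z)$. Applying (1) to $c'$ and (2) to $c$, both at $t'$, we get $r_{c'}(z)\leq\max S_c(x)+O(1)$. The same holds with $c$ and $c'$ exchanged. If $r_{c'}(z)\leq r_c(z)$, then $r_c(z)$ is near $S_{c'}(x)$, so $c'$ is near $\pi_c(z)$ by Lemma (\ref{span-lemma}). Otherwise, in the same way, $\pi_{c'}(z)$ is near $c$. As $\pi_{c'}(z)$ is also near $T(z,x)$, we conclude by Lemma (\ref{entry-lemma}).
\end{proof}

In particular, each triangle has $O(1)$ centers, and at least one. We can thus define, for $c\in\Cen$ and $t\in\N$,
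\begin{equation*}
m_c\coloneqq\frac{\mu_c}{\sum_{c'\in\Cen}\mu_{c'}}\quad\text{and}\quad\Theta_t\coloneqq\sum_{c\,:\,r_c(z)\geq t}m_c\text.
\end{equation*}
The functions $m_c$ are symmetric in their three variables, and their sum is $1$. The sum $\Theta_t$ involves centers at arbitrarily large distances from $z$, yet its Schur norm stays bounded.

\begin{proposition}\label{theta-prop}
We have $\schur{m_c}=O(1)$ and $\schur{\Theta_t}=O(1)$.
\end{proposition}

\begin{proof}
Fix $c$. For $c'\in\Cen$, let $A_{c'}$ be the set of $x\in G$ such that $c'$ is near $\pi_c(z)$ or $\pi_c(x)$, with the constant of Lemma (\ref{branch-lemma}), Assertion (3). These sets have multiplicity $O(1)$. By Lemma (\ref{overlap-lemma}), the integer valued kernel $N\coloneqq\sum_{c'}\mu_{c'}\one_{A_{c'}\times A_{c'}}$ has Schur norm $O(1)$. On the support of $\mu_c$, it is the number of centers. Hence $m_c=\mu_c/\max\{N,1\}$ has Schur norm $O(1)$.

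Now fix $t$. If $d(z,x)\geq t$, let $\Cen(x)$ be the set of members of $\Cen$ near $x_t$, with the constant of Lemma (\ref{branch-lemma}), Assertion (1). Otherwise, let $\Cen(x)\coloneqq\emptyset$. The kernel $|\Cen(x)\cap\Cen(y)|$ is an inner product of vectors of norm $O(1)$. So $E(x,y)\coloneqq\min\{1,|\Cen(x)\cap\Cen(y)|\}$ has Schur norm $O(1)$. We write
\begin{equation*}
\Theta_t-E=\sum_{c\,:\,r_c(z)\geq t}m_c\,(1-E)-\sum_{c\,:\,r_c(z)<t}m_c\,E\text.
\end{equation*}
If a term of the first sum is nonzero at $(x,y)$, then Lemma (\ref{branch-lemma}), Assertion (1) forces $t>\min\{d(z,x),d(z,y)\}\geq r_c(z)-O(1)$. Thus $t$ is near both $S_c(x)$ and $S_c(y)$. For a term of the second sum, the same conclusion follows from Assertion (2). In both cases, $c$ is near $x_t$ and near $y_t$. The sets $\{x:c\text{ is near }x_t\}$ have multiplicity $O(1)$, and we conclude by Lemma (\ref{overlap-lemma}).
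\end{proof}

\subsection{Main result}

A triangle with center $c$ consists, up to bounded error, of three legs of lengths $r_c(x),r_c(y),r_c(z)$, attached to a triangle inside $c$. We introduce cutoffs for both parts. Let $W$ be a power of $2$. For $c\in\Cen$ and $p,p'\in c$, we set
\begin{equation*}
\chi_W(p,p')\coloneqq\frac{|B(p,W)\cap B(p',2W)|}{|B(p,W)|}\text,
\end{equation*}
where the closed balls are taken in $c$. This kernel takes values in $[0,1]$. It equals $1$ if $d(p,p')\leq W$, and $0$ if $d(p,p')>3W$. Its Schur norm is at most $(|B(p,2W)|/|B(p,W)|)^{1/2}=O(1)$. We then set
\begin{equation*}
\chi_W^c(x,y,z)\coloneqq\chi_W(\pi_c(x),\pi_c(y))\,\chi_W(\pi_c(y),\pi_c(z))\,\chi_W(\pi_c(z),\pi_c(x))\text.
\end{equation*}
The \emph{$W$-cube} of index $k\in\N^3$ is $Q=J_1\times J_2\times J_3$, where $J_i\coloneqq[k_iW,(k_i+1)W)$. We write
\begin{equation*}
\one_Q^c(x,y,z)\coloneqq\one_Q(r_c(x),r_c(y),r_c(z))\quad\text{and}\quad M_Q\coloneqq\sum_{c\in\Cen}m_c\,\chi_W^c\,\one_Q^c\text.
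\end{equation*}
Counting centers gives the bound $O(W)$ for the Schur norm of $M_Q$. Since the commutator will gain only a factor $W$, we need to do better.

\begin{lemma}\label{cube-lemma}
When any one of its variables is fixed, $M_Q$ has Schur norm $O(\sqrt W)$.
\end{lemma}

\begin{proof}
By cyclic symmetry, we may fix $z$. Only those $c$ with $r_c(z)\in J_3$ contribute. For these, the sets $A_c\coloneqq\{x:c\in I(x)\}$ have multiplicity $O(W)$ by Lemma (\ref{span-lemma}), and $m_c$ is supported on $A_c\times A_c$. Let
\begin{equation*}
t_c\coloneqq\lfloor r_c(z)\rfloor,\qquad f_t(x)\coloneqq\one_{J_1}(d(z,x)-t),\qquad g_t(y)\coloneqq\one_{J_2}(d(z,y)-t)\text.
\end{equation*}
Let $A'_c$ be the set of $x\in A_c$ for which $S_c(x)$ has length at least $W/2$, or is near $d(z,x)-j$ for an endpoint $j$ of $J_1$ or $J_2$. These sets have multiplicity $O(1)$, again by Lemma (\ref{span-lemma}). The numbers $t_c$ and $d(z,x)-r_c(x)$ are near the two ends of $S_c(x)$. So, with a suitable constant in the definition of $A'_c$, we have for all $x,y\in A_c\setminus A'_c$:
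\begin{equation*}
\one_Q^c(x,y,z)=f_{t_c}(x)g_{t_c}(y)\quad\text{and}\quad\chi^c_W(x,y,z)=1\text.
\end{equation*}
The kernel $m_c\cdot(\chi_W^c\one_Q^c-f_{t_c}\otimes g_{t_c})$ is thus the sum of two kernels of Schur norm $O(1)$, supported on $A'_c\times A_c$ and on $A_c\times A'_c$. By Lemma (\ref{overlap-lemma}), $M_Q$ is within $O(\sqrt W)$, in Schur norm, of
\begin{equation*}
\sum_{t\in J_3\cap\N}(\Theta_t-\Theta_{t+1})\cdot(f_t\otimes g_t)\text.
\end{equation*}
We sum by parts. Apart from two boundary terms, we obtain fewer than $W$ terms
\begin{equation*}
\Theta_t\cdot\left((f_t-f_{t-1})\otimes g_t+f_{t-1}\otimes(g_t-g_{t-1})\right)\text.
\end{equation*}
The supports of the functions $f_t-f_{t-1}$ have multiplicity $2$, as do those of the functions $g_t-g_{t-1}$. Proposition (\ref{theta-prop}) and Lemma (\ref{overlap-lemma}) conclude the proof.
\end{proof}

\begin{definition}\label{sep-def}
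Two subsets of $G$ are \emph{$\delta$-separated} when there exist $p\in X$ and $r\in\R$ such that $d(p,\cdot)\leq r$ on one of them and $d(p,\cdot)\geq r+\delta$ on the other. For a bounded operator $b$ on $\ell^2(G)$, we let $\Sep(b)$ be the supremum of $\delta\|\one_Ab\one_B\|$ over all $\delta>0$ and all $\delta$-separated sets $A,B$.
\end{definition}

\begin{theorem}\label{multiplier-thm}
There exists $W_0$ such that, for each power $W\geq W_0$ of $2$, there are invariant functions $\Phi_W,\Psi_W^1,\Psi_W^2,\Psi_W^3$ on $G^3$, of Schur norm $O(\sqrt W)$, with the following properties.
\begin{enumerate}
\item We have $0\leq\Phi_W\leq1$, and $\Phi_W=1$ on the triples of diameter at most $W/2$.
\item We have $\Phi_{2W}-\Phi_W=\Psi_W^1+\Psi_W^2+\Psi_W^3$.
\item For $j\in\{1,2,3\}$ and every bounded operator $b$, we have $\|(\Psi_W^j)^{[j]}\bullet b\|=O(W^{-1/2})\,\Sep(b)$.
\item There are sets $\Mid_W(x,y)\subseteq X$, each covered by $O(W^{D+1})$ balls of radius $1$, such that $\Mid_W(xg,yg)=g^{-1}\Mid_W(x,y)$ and
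\begin{equation*}
\Phi_W(x,y,z)\neq0\implies\Mid_W(x,y)\cap\Mid_W(y,z)\cap\Mid_W(z,x)\neq\emptyset\text.
\end{equation*}
\end{enumerate}
\end{theorem}

\begin{proof}
We first work with our fixed realization, and obtain invariance at the end. We take $W_0$ large compared with the constants met so far.

Let $U_W$ be the union of the $W$-cubes whose index satisfies $\max_{i,j}|k_i-k_j|\leq10$. The set $U_{2W}$ contains $U_W$, and it is a union of $W$-cubes with $\max_{i,j}|k_i-k_j|\leq21$. We partition the $W$-cubes in $U_{2W}\setminus U_W$ into three families $\mathscr Q_j$, so that in $\mathscr Q_j$, the two coordinates of the index other than $k_j$ differ by at least $11$.

Changing one factor at a time, we write $\chi^c_{2W}-\chi^c_W=\psi_1^c+\psi_2^c+\psi_3^c$. Here $\psi_j^c$ is a product of three factors, one of which is $\chi_{2W}-\chi_W$, evaluated at the projections of the two variables other than the $j$-th. With $Q$ ranging over $W$-cubes, we define
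\begin{equation}\label{psi-eq}
\Phi_W\coloneqq\sum_{Q\subseteq U_W}M_Q,\qquad\Psi_W^j\coloneqq\sum_{Q\in\mathscr Q_j}M_Q+\sum_{Q\subseteq U_{2W}}\sum_{c\in\Cen}m_c\,\psi_j^c\,\one_Q^c\text.
\end{equation}
Assertion (2) holds by construction. Assertion (1) follows from $\sum_cm_c=1$ and Expression (\ref{additive-eq}).

\medskip

\emph{Schur norms.} We fix the third variable $z$; the other two cases are identical. On the support of a term indexed by $Q$, the three distances $d_c$ are at most $6W$. Expression (\ref{additive-eq}) then gives
\begin{equation}\label{shell-eq}
d(z,x)-(k_1+k_3)W\in[-W,8W]\quad\text{and}\quad d(z,y)-(k_2+k_3)W\in[-W,8W]\text.
\end{equation}
Thus each $x$, and each $y$, is involved with $O(1)$ cubes $Q\subseteq U_{2W}$. By Lemma (\ref{overlap-lemma}), it suffices to estimate the contribution of a single cube, both for Schur norms and for operator norms.

Lemma (\ref{cube-lemma}) handles $M_Q$. Each term $m_c\psi_j^c\one_Q^c$ has Schur norm $O(1)$. It vanishes unless $r_c(z)\in J_3$ and one of the three distances $d_c$ exceeds $W$. In that case, $S_c(x)$ or $S_c(y)$ has length at least $W/2$. As in the proof of Lemma (\ref{cube-lemma}), each term splits into two parts supported on $A'_c\times A_c$ and $A_c\times A'_c$. The sum over $c$ therefore costs a factor $O(\sqrt W)$.

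\medskip

\emph{Assertion (3).} We treat $j=3$, the other cases being identical. If $Q\in\mathscr Q_3$, then by Expression (\ref{shell-eq}), the kernel $M_Q$ is supported on the product of two $W$-separated sets. Hence $\|M_Q\bullet b\|=O(\sqrt W)\,\Sep(b)/W$.

For the double sum in Expression (\ref{psi-eq}), the sum over $c$ costs a factor $O(\sqrt W)$ in operator norm as well. It thus suffices to prove that
\begin{equation}\label{core-eq}
\|(m_c\,\psi_3^c\,\one_Q^c)\bullet b\|=O(1/W)\,\Sep(b)\text.
\end{equation}
On the support of this kernel, $\pi_c(x)$ and $\pi_c(y)$ lie in the ball $B(\pi_c(z),6W)$ of $c$. By our growth estimate, this ball is covered by $O(1)$ sets of diameter at most $W/10$. We can therefore partition the relevant rows, and the relevant columns, into $O(1)$ sets on which $\pi_c$ and $r_c$ vary by at most $W/10$.

Let $A\times B$ be one of the resulting blocks, and suppose that it contains a point $(x',y')$ of the support. Then $d_c(x',y')>W$. Assume $r_c(x')\leq r_c(y')$, the other case being symmetric, and let $p\coloneqq\pi_c(x')$. For $x\in A$ and $y\in B$, the triangle inequality and Expression (\ref{additive-eq}), applied to $p$ and $y$, give
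\begin{equation*}
d(p,x)\leq r_c(x')+\tfrac{2}{10}W\quad\text{and}\quad d(p,y)\geq r_c(y')+\tfrac{8}{10}W-O(1)\text.
\end{equation*}
So $A$ and $B$ are $W/2$-separated, and $\|\one_Ab\one_B\|\leq2\Sep(b)/W$. This proves Expression (\ref{core-eq}).

\medskip

\emph{Assertion (4).} Let $C$ be a large constant. Let $V(x,y)$ be the set of $v\in T(x,y)$ with $|d(v,x)-d(v,y)|\leq CW$. We let $\Mid_W(x,y)$ consist of all $u\in X$ such that, for some $v\in V(x,y)$:
\begin{itemize}
\item either $d(u,v)\leq C$,
\item or $d(u,v)\leq CW$, and $u$ lies in some $P\in\Per$ with $d(v,P)\leq C$.
\end{itemize}
These sets are equivariant and do not depend on the realization. All points of $V(x,y)$ are near a single geodesic segment of length $O(W)$, so $\Mid_W(x,y)$ is covered by $O(W^{D+1})$ balls of radius $1$.

If $\Phi_W(x,y,z)\neq0$, then there is a center $c$ for which the three legs differ by at most $11W$ and the three distances $d_c$ are at most $3W$. The point $\pi_c(x)$ then lies in all three sets. For $\Mid_W(y,z)$, for instance, we take for $v$ a point of $T(y,z)$ near $\pi_c(y)$.

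\medskip

\emph{Invariance.} The geodesics $[z,x]$ were used only in estimates. The functions in Expression (\ref{psi-eq}) depend measurably on the realization, and their values do not change if we translate the realization by $g^{-1}$ and replace $(x,y,z)$ by $(xg,yg,zg)$. Their expectations are therefore invariant. All our conclusions pass to expectations, because Schur norms and operator norms are convex and are computed on finite submatrices.
\end{proof}

\section{Metric Spectral Triples from Proper Cocompact Actions}\label{main-sec}

We now combine the results of the two previous sections.

\subsection{The Spectral Triples}\label{setting-sec}

Let $(X_i,H_i,\Per_i)$, for $1\leq i\leq n$, be admissible spaces, with distances $d_i$. If $n\geq2$, we assume that all peripheral subgroups have infinite index. We fix $q\in(1,\infty]$, and we endow $X\coloneqq X_1\times\cdots\times X_n$ with the distance $d\coloneqq\|(d_1,\ldots,d_n)\|_{\ell^q}$.

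Let $G$ be a discrete group with a morphism to $H_1\times\cdots\times H_n$, such that the resulting action on $X$ is proper and cocompact. The actions on the factors need not be proper. Let $o\in X$, and let $\Len$ be a length function on $G$ such that
\begin{equation*}
\sup_{g\in G}|\Len(g)-d(o,go)|<\infty\text.
\end{equation*}
We fix a $2$-cocycle $\sigma$ and use the notation of Section (\ref{criterion-sec}). From now on, implied constants may depend on all of these data, except for $\sigma$. As before, $x\in G$ stands for the point $x^{-1}o$ of $X$, or for its coordinate in $X_i$. We write $\Sep_i$ for the quantity of Definition (\ref{sep-def}) in the factor $X_i$.

\begin{lemma}\label{factor-lemma}
For all $b\in\dom{\Lip}$ and all $i$, we have $\Sep_i(b)=O(\|b\|_\Lip)$.
\end{lemma}

\begin{proof}
For $\phi:G\rightarrow\R$, let $[\phi,b]$ be the matrix with entries $(\phi(x)-\phi(y))b(x,y)$. Suppose that $\phi\leq r$ on $A$ and $\phi\geq r+\delta$ on $B$. On $A\times B$, the kernel
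\begin{equation*}
\frac{1}{\phi(y)-\phi(x)}=\int_0^\infty e^{-s(r-\phi(x))}e^{-s(\phi(y)-r)}\,ds
\end{equation*}
has Schur norm at most $1/\delta$. Therefore
\begin{equation}\label{gap-eq}
\|\one_Bb\one_A\|=\|\one_Ab\one_B\|\leq\|[\phi,b]\|/\delta\text.
\end{equation}
Since $b$ commutes with $\rho(g)$, we have $\|[\phi,b]\|=\Lip(b)$ when $\phi(x)=\Len(xg^{-1})$. By cocompactness, for each $u\in X$, the function $d(u,\cdot)$ is uniformly within $O(1)$ of such a function. Hence
\begin{equation}\label{base-eq}
\|[d(u,\cdot),b]\|=O(\|b\|_\Lip)\quad\text{for all }u\in X\text.
\end{equation}
This settles the case $n=1$. The case of a bounded factor $X_i$ is trivial, so we assume that $n\geq2$ and that $X_i$ is unbounded.

Let $p\in X_i$. There are sequences $(u_k)$ and $(v_k)$ in $X_i$, both tending to infinity, with $p$ near $T(u_k,v_k)$. Indeed, if $\Per_i=\emptyset$, we translate the midpoints of long geodesics near $p$ by elements of $H_i$. Otherwise, let $P\in\Per_i$. Both $P$ and $d_i(\cdot,P)$ are unbounded. Choose $u$ far from $P$, a closest point $p'\in P$ to $u$, and $v\in P$ far from $p'$. By (T4), the point $p'$ is near $T(u,v)$, and we translate it near $p$.

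Passing to subsequences, we assume that the functions $d_i(u_k,\cdot)-d_i(u_k,p)$ and $d_i(v_k,\cdot)-d_i(v_k,p)$ converge pointwise on $G$, to $\beta$ and $\beta'$. For each $x$, by (T1), the point $p$ is near a geodesic from $x$ to $u_k$ or to $v_k$. Thus, for some $K'=O(1)$,
\begin{equation*}
d_i(p,\cdot)-K'\leq\max\{\beta,\beta'\}\leq d_i(p,\cdot)\text.
\end{equation*}
Let $\tilde u_k\in X$ be obtained from $o$ by replacing its $i$-th coordinate by $u_k$. Since $q>1$, we have $d(\tilde u_k,x)-d_i(u_k,x)\rightarrow0$ for each $x$. So $[\beta,b]$ is the entrywise limit of $[d(\tilde u_k,\cdot),b]$, and its norm is $O(\|b\|_\Lip)$ by Expression (\ref{base-eq}). The same holds for $\beta'$.

Suppose now that $d_i(p,\cdot)\leq r$ on $A$ and $d_i(p,\cdot)\geq r+\delta$ on $B$. If $\delta\leq2K'$, then $\delta\|\one_Ab\one_B\|\leq2K'\|b\|$. Otherwise, $\beta$ and $\beta'$ are at most $r$ on $A$, and $B$ splits into two parts on which $\beta$ and $\beta'$, respectively, are at least $r+\delta/2$. We conclude by Expression (\ref{gap-eq}).
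\end{proof}

The next lemma is the change of base point on which our argument rests.

\begin{lemma}\label{cyclic-lemma}
Let $m$ be an invariant function on $G^3$ of finite Schur norm, and let $b\in\A$ be self-adjoint. The number
\begin{equation*}
\tr_m(b)\coloneqq\left\langle(m^{[j]}\bullet b)\,b\delta_e,\,b\delta_e\right\rangle
\end{equation*}
does not depend on $j\in\{1,2,3\}$.
\end{lemma}

\begin{proof}
Each of the three expressions is norm continuous in $b$, so we may assume that $b$ is a finite linear combination of the unitaries $\lambda(g)$. Since $b$ commutes with $\rho(g)$, we have $b(xg,yg)=\sigma(x,g)\overline{\sigma(y,g)}\,b(x,y)$. The function
\begin{equation*}
(x,y,z)\longmapsto m(x,y,z)\,b(x,y)\,b(y,z)\,b(z,x)
\end{equation*}
is therefore invariant, and it is supported on finitely many orbits. For each $j$, our expression is the sum of this function over $G^3/G$, computed with the representatives whose $j$-th coordinate is $e$.
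\end{proof}

\subsection{Main result}

\begin{theorem}\label{main-thm}
With the notation and assumptions of Subsection (\ref{setting-sec}), the spectral triple
\begin{equation*}
\left(C^\ast_{\mathrm{red}}(G,\sigma),\ell^2(G),M_\Len\right)
\end{equation*}
is metric. Moreover, there exist $C>0$ and $\alpha\in(0,1)$, independent of $\sigma$, such that
\begin{equation*}
\|a\|\leq C\,\|a\|_2^\alpha\,\Lip(a)^{1-\alpha}
\end{equation*}
for all $a\in\dom{\Lip}$ with $\tr(a)=0$.
\end{theorem}

\begin{proof}
We check the hypothesis of Theorem (\ref{criterion-thm}). Let $b\in\dom{\Lip}$ be positive. We denote by $\Phi_{i,W}$, $\Psi_{i,W}^j$ and $\Mid_{i,W}$ the objects given by Theorem (\ref{multiplier-thm}) for the factor $X_i$, with a common threshold $W_0$. Let $w\geq W_0$ be a power of $2$, and set
\begin{equation*}
w_i\coloneqq w^{2^{i-1}}\quad\text{and}\quad\Pi_i\coloneqq\Phi_{1,w_1}\cdots\Phi_{i,w_i}\text,
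\end{equation*}
with $\Pi_0\coloneqq1$. Thus $\tr_{\Pi_0}(b)=\tr(b^3)$. Since $w_1\cdots w_{i-1}=w_i/w$, we have
\begin{equation}\label{Pi-eq}
\schur{\Pi_{i-1}}=O\left(\sqrt{w_i/w}\right)\text.
\end{equation}

\begin{claim}\label{step-claim}
For $1\leq i\leq n$, we have $|\tr_{\Pi_{i-1}}(b)-\tr_{\Pi_i}(b)|=O(w^{-1/2})\,\|b\|_\Lip\|b\|_2^2$.
\end{claim}

Let $m_W\coloneqq\Pi_{i-1}(1-\Phi_{i,W})$, and let $E_W\coloneqq\{x\in G:d(e,x)\leq W/4\}$. The kernel $m_W^{[3]}$ vanishes on $E_W\times E_W$, so
\begin{equation*}
|\tr_{m_W}(b)|\leq2\schur{m_W}\|b\|\,\|b\|_2\,\|\one_{G\setminus E_W}b\delta_e\|\text.
\end{equation*}
As $W\rightarrow\infty$ with $w$ fixed, the Schur norm grows at most like $\sqrt W$. The last factor is $O(\Lip(b)/W)$ by Expression (\ref{tail-eq}). Hence $\tr_{m_W}(b)\rightarrow0$, and with $W$ ranging over powers of $2$,
\begin{equation*}
\tr_{\Pi_{i-1}}(b)-\tr_{\Pi_i}(b)=\sum_{W\geq w_i}\sum_{j=1}^3\tr_{\Pi_{i-1}\Psi_{i,W}^j}(b)\text.
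\end{equation*}
By Lemma (\ref{cyclic-lemma}), we may compute the term of index $j$ from the $j$-th vertex. By Theorem (\ref{multiplier-thm}) and Lemma (\ref{factor-lemma}), its modulus is at most
\begin{equation*}
\schur{\Pi_{i-1}}\left\|(\Psi_{i,W}^j)^{[j]}\bullet b\right\|\|b\|_2^2=\schur{\Pi_{i-1}}\,O(W^{-1/2})\,\|b\|_\Lip\|b\|_2^2\text.
\end{equation*}
Summing the geometric series and using Expression (\ref{Pi-eq}) proves Claim (\ref{step-claim}).

\begin{claim}\label{HS-claim}
There exists $\nu_0>0$, depending only on the spaces $X_i$, such that $|\tr_{\Pi_n}(b)|=O(w^{\nu_0})\,\|b\|_2^3$.
\end{claim}

We prove this for every self-adjoint $b\in\A$. By continuity, we may assume that $b$ is a finite linear combination of the unitaries $\lambda(g)$. Choose $R$ such that each point of $X$ is within $R$ of a point of $Go$. For $x,y\in G$, let $F(x,y)$ be the set of $u\in G$ within distance $R$ of $\prod_i\Mid_{i,w_i}(x,y)$. Then $F(xg,yg)=F(x,y)g$. Since the action is proper and cocompact, Theorem (\ref{multiplier-thm}) gives $|F(x,y)|=O(w^{\nu_1})$, for some $\nu_1>0$ depending only on the spaces $X_i$. It also gives
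\begin{equation*}
0\leq\Pi_n(x,y,z)\leq|F(x,y)\cap F(y,z)\cap F(z,x)|\text.
\end{equation*}
So $|\tr_{\Pi_n}(b)|$ is at most the sum of $|b(x,y)b(y,z)b(z,x)|$ over the $G$-orbits of the quadruples $(x,y,z,u)$ with $u$ in this intersection. We choose the representatives with $u=e$, and we set $h(x,y)\coloneqq|b(x,y)|\,\one_{F(x,y)}(e)$. By the Cauchy--Schwarz inequality,
\begin{equation*}
|\tr_{\Pi_n}(b)|\leq\sum_{x,y,z\in G}h(x,y)h(y,z)h(z,x)\leq\Big(\sum_{x,y\in G}h(x,y)^2\Big)^{3/2}\text.
\end{equation*}
The last sum is a sum over the orbits of the triples $(x,y,u)$ with $u\in F(x,y)$. Choosing now the representatives with $y=e$, we find
\begin{equation*}
\sum_{x,y\in G}h(x,y)^2=\sum_{x\in G}|F(x,e)|\,|b(x,e)|^2=O(w^{\nu_1})\,\|b\|_2^2\text.
\end{equation*}
This proves Claim (\ref{HS-claim}), with $\nu_0=3\nu_1/2$.

\medskip

Together, our two claims give
\begin{equation*}
\tr(b^3)=O(1)\,\|b\|_2^2\left(w^{\nu_0}\|b\|_2+w^{-1/2}\|b\|_\Lip\right)\text.
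\end{equation*}
Given $s\geq1$, we let $w$ be the least power of $2$ with $w\geq W_0s^2$. We obtain Expression (\ref{cubic-eq}) with $\nu=2\nu_0$, and with a constant $C_0$ independent of $\sigma$. Theorem (\ref{criterion-thm}) concludes the proof.
\end{proof}

We now derive the results announced in the introduction.

\begin{corollary}\label{relhyp-cor}
Let $G$ be a finitely generated group, hyperbolic relative to a finite family of virtually nilpotent subgroups. The conclusions of Theorem (\ref{main-thm}) hold for the word length of every finite generating set of $G$, and for every $2$-cocycle.
\end{corollary}

\begin{proof}
Finite subgroups can be removed from the peripheral family. The Cayley graph of $G$ is then an admissible space of kind (B), with $H=G$. We apply Theorem (\ref{main-thm}) with $n=1$.
\end{proof}

\begin{corollary}\label{lattice-cor}
For $1\leq i\leq n$, let $S_i$ be either a connected simple Lie group of real rank one with finite center, or the group of rational points of a simple algebraic group of rank one over a non-Archimedean local field. Let $X$ be the product of the associated symmetric spaces and Bruhat--Tits trees, with its CAT(0) metric, and let $o\in X$. Let $G$ be a cocompact lattice in $S_1\times\cdots\times S_n$. The conclusions of Theorem (\ref{main-thm}) hold for every length function on $G$ at bounded distance from $g\mapsto d(o,go)$, and for every $2$-cocycle.
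\end{corollary}

\begin{proof}
Each factor of $X$ is an admissible space of kind (A), and $G$ acts properly and cocompactly on $X$. We apply Theorem (\ref{main-thm}) with $q=2$.
\end{proof}

When $G$ is torsion free, $g\mapsto d(o,go)$ is itself a length function. In general, one may take $\Len(g)=\max\{1,d(o,go)\}$ for $g\neq e$. Finally, the choice $q=\infty$ gives word lengths on direct products, such as $\F_2\times\F_2$.

\begin{corollary}
For $1\leq i\leq n$, let $G_i$ be a group with a finite symmetric generating set $\Sigma_i$ containing $e$. Assume that $G_i$ is hyperbolic relative to a finite, possibly empty, family of virtually nilpotent subgroups of infinite index. The conclusions of Theorem (\ref{main-thm}) hold for $G_1\times\cdots\times G_n$ with the word length of $\Sigma_1\times\cdots\times\Sigma_n$, and for every $2$-cocycle.
\end{corollary}

\begin{proof}
This word length is the maximum of the word lengths of the coordinates. We apply Theorem (\ref{main-thm}) to the product of the Cayley graphs, with $q=\infty$.
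\end{proof}

\end{document}
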